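\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\F}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\Large\bf SHARP REGULARIZATION BY STABLE NOISE\\ FOR THE STOCHASTIC HEAT EQUATION}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\textbf{Abstract}\end{center}
We study the heat equation on the $d$-dimensional torus with a bounded drift and symmetric $\alpha$-stable space-time white noise, for $\alpha<\min(2,1+2/d)$. We prove strong existence and pathwise uniqueness when $\alpha>1$ and the drift is only measurable, and when $\alpha\le1$ and the drift is $\beta$-H\"older continuous with $\beta>(d+2)(1-\alpha)/(d+2-d\alpha)$. Below this exponent even uniqueness in law can fail. For systems the same conditions give weak well-posedness. The proofs rest on a perturbation series estimated locally in space-time and on a multiscale coupling of the jumps. We also obtain weak well-posedness of Burgers-type systems with bounded measurable flux, including the case of Gaussian white noise.

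\section{Introduction}

This paper is concerned with uniqueness for the stochastic heat equation
\begin{equation}\label{SHE}
\partial_tu=\Delta u+b(t,x,u)+\dot L,\qquad u(0,\cdot)=u_0,
\end{equation}
on $D=(0,T)\times\T^d$, where $\T^d=\R^d/\mathbb Z^d$ and $d\ge1$. The unknown takes values in $\R^N$, the datum $u_0$ is deterministic and integrable, and $b:D\times\R^N\to\R^N$ is bounded and Borel. The noise $\dot L$ is a non-degenerate symmetric $\alpha$-stable space-time white noise. We always assume
\begin{equation}\label{range}
0<\alpha<\min(2,\,1+2/d),
\end{equation}
which is the range where the stochastic convolution is defined pointwise.

Equation \eqref{SHE} is a continuum of copies of the SDE $dX_t=b(X_t)dt+dL_t$ in $\R^N$, coupled by the Laplacian. For the SDE, much is known about how noise restores uniqueness. With Brownian noise, every bounded Borel drift is allowed (Veretennikov \cite{Ver}). For stable noise and $N=1$, Tanaka, Tsuchiya and Watanabe \cite{TTW} obtained pathwise uniqueness for bounded continuous $b$ when $\alpha\ge1$, and gave $\beta$-H\"older counterexamples for $\beta<1-\alpha$. Priola \cite{Pr} proved pathwise uniqueness for every $N$ when $\alpha\ge1$ and $\beta>1-\alpha/2$. The restriction $\alpha\ge 1$ was removed in \cite{CSZ,CZZ}. We refer to \cite{Zhao,CMP} for the weak theory down to the exponent $1-\alpha$, and to \cite{ABM} for distributional drifts.

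For \eqref{SHE} with Gaussian white noise and $d=N=1$, Gy\"ongy and Pardoux \cite{GP} proved strong well-posedness for bounded Borel drifts by means of Girsanov's theorem. Later developments include \cite{DFPR,BM1,ABLM,BM2}. A pure jump noise has no Cameron--Martin shifts, so the argument of \cite{GP} is not available for it. The work on L\'evy white noise known to us concerns regular drifts \cite{SLB,CDH}, or irregular noise coefficients \cite{Mu,My,YZ}. H\"older drifts are treated in \cite{SXX} for cylindrical stable noise. That noise acts independently on the eigenfunctions of the linear part and, in contrast with the Gaussian case, is different from white noise. We know of no earlier result in which stable white noise restores uniqueness.

Our non-degeneracy assumption is the one of \cite{Pr}; see Hypothesis \ref{nondeg}. It holds for every non-zero scalar noise, for rotationally invariant noise, and for noise with independent non-zero components. Set
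\begin{equation}\label{exponents}
H=\frac{d+2-d\alpha}{2\alpha},\qquad
\beta_*=1-\frac1H=\frac{(d+2)(1-\alpha)}{d+2-d\alpha}.
\end{equation}
We call $b$ \emph{$\beta$-H\"older} if $|b(t,x,y)-b(t,x,y')|\le C|y-y'|^\beta$ uniformly in $(t,x)$. No regularity in $(t,x)$ is ever required. Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{range} and Hypothesis \ref{nondeg}. Let $b$ be bounded and Borel, and suppose that one of the following holds:
\begin{itemize}
\item[(A)] $\alpha>1$;
\item[(B)] $\alpha\le1$ and $b$ is $\beta$-H\"older for some $\beta\in(\beta_*,1)$.
\end{itemize}
Then:
\begin{itemize}
\item[(i)] for every $N\ge1$, equation \eqref{SHE} has a weak solution, and it is unique in law;
\item[(ii)] if $N=1$, there is a strong solution and pathwise uniqueness holds;
\item[(iii)] if $N=1$ and $b$ is continuous in its last variable, then for almost every realization of the noise the equation has exactly one solution, adapted or not.
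\end{itemize}
\end{theorem}

Assertion (iii) is uniqueness in the sense of Davie \cite{Da}. Neither the value $1$ in (A) nor the exponent $\beta_*$ in (B) can be lowered.

\begin{theorem}\label{sharp}
Let $N=1$, $\alpha<1$ and $0<\beta<\beta_*$. There is a bounded $\beta$-H\"older drift $b=b(t,y)$ such that \eqref{SHE}, with $u_0=0$, has two strong solutions with different laws.
\end{theorem}

The exponent $\beta_*$ has a simple meaning. In a short time $t$ the noise moves $u(t,x)$ by about $t^H$, while a $\beta$-H\"older drift can separate two solutions by $t^{1/(1-\beta)}$. The first effect dominates exactly when $\beta>\beta_*$. If we formally put $d=0$, then $H=1/\alpha$ and $\beta_*$ becomes the exponent $1-\alpha$ of \cite{TTW}, while the condition of \cite{Pr} reads $\beta>1-1/(2H)$. Theorem \ref{main} goes well below the latter. For $d=1$, for instance, that condition would admit bounded drifts only for $\alpha>3/2$.

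We do not decide the borderline case $\beta=\beta_*$. Nor do we claim pathwise uniqueness for systems: already for SDEs with additive Brownian noise it can fail while uniqueness in law holds \cite{HR}.

The argument for case (A) also covers drifts in divergence form.

\begin{theorem}\label{flux}
Assume \eqref{range}, Hypothesis \ref{nondeg} and $\alpha>(d+2)/(d+1)$. Alternatively, let $d=1$ and let $\dot L$ be an $\R^N$-valued Gaussian space-time white noise. If $b,g_1,\dots,g_d:D\times\R^N\to\R^N$ are bounded and Borel, then
\begin{equation}\label{burgers}
\partial_tu=\Delta u+b(t,x,u)+\sum_{k=1}^d\partial_{x_k}\big[g_k(t,x,u)\big]+\dot L,\qquad u(0,\cdot)=u_0,
\end{equation}
has a weak solution, and it is unique in law.
\end{theorem}

In the Gaussian case \eqref{burgers} is critical for the Hilbert space approach through Kolmogorov equations, where it has been studied under continuity assumptions on the nonlinearity; see \cite{Pr2} and also \cite{Thr}. We use instead the fact that the nonlinearity is local in space.

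Theorem \ref{main} is proved in Section 4, using the linear estimates of Section 3. The main point is uniqueness in law, and the two cases need different arguments.

In case (A) we expand the finite-dimensional distributions of an arbitrary solution in powers of $b$. Such series are classical for stable SDEs; see for example \cite{BJ}. Here the $n$-th term contains $n$ derivatives, attached to $n$ points of space-time. We show that each derivative can be absorbed by its own independent portion of the noise, located just after the corresponding point (Theorem \ref{deriv}). The $n$-th term is then at most $(Cn^{1/\alpha})^n/n!$.

In case (B) we couple an arbitrary solution with the solution of a regularized equation. Couplings with a control were used to prove weak uniqueness for Gaussian equations in \cite{KS,BM2}, where the control is removed by Girsanov's theorem. Couplings of jumps for SDEs can be found in \cite{LW}. Our coupling preserves the law of the noise exactly. The difference of the drifts in a small box is cancelled, up to a term with vanishing moments, by changing the sizes of a few nearby jumps. This change is a randomized rounding. Its rare errors are passed to a coarser scale and treated in the same way, and a bounded number of scales turns out to be enough.

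Strong existence is obtained by the monotone approximation of \cite{GP}. Together with uniqueness in law it gives pathwise uniqueness, as in \cite{Ch}. Theorems \ref{sharp} and \ref{flux} are proved in Section 5. Throughout, $c$ and $C$ are positive constants that may vary from line to line.

\section{Preliminaries and notation}

We write $z=(t,x)$, $z'=(t',x')$, $z_i=(t_i,x_i)$ for points of $\R\times\T^d$. The parabolic distance is given by $\|z\|=\max(|t|^{1/2},|x|_\infty)$, where $|x|_\infty$ is the distance from $0$ in $\T^d$ for the maximum norm. A ball of radius $\rho$ has volume at most $C\rho^{d+2}$.

Let $p$ be the kernel of $\partial_t-\Delta$ on $\T^d$, with $p=0$ for $t\le0$. Away from the origin it is smooth and solves the heat equation. For bounded $t$,
\begin{equation}\label{kernel}
|\partial_t^iD_x^jp(z)|\le C_{ij}\|z\|^{-d-2i-j}.
\end{equation}
For a finite vector measure $\lambda$ we denote by $|\lambda|$ its total variation norm, and we set
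\[
G\lambda(z)=\int p(z-z')\,\lambda(dz').
\]
A function $f$ on $D$ is identified with the measure $1_Df\,dz$. The operator $G$ is \emph{causal}: its output up to time $t$ depends only on its input before time $t$. It maps bounded subsets of $L^\infty(D)$ to relatively compact subsets of $C(\overline D)$. We write $L^0$ for the Polish space of measurable maps $D\to\R^N$, with convergence in measure.

A general reference for stable random measures is \cite{ST}. Let $\mu$ be a finite symmetric measure on the unit sphere $\Sp$ of $\R^N$. Let $\cN$ be a Poisson random measure on $((0,\infty)\times\T^d)\times\Sp\times(0,\infty)$ with intensity
\[
dz\,\mu(d\theta)\,r^{-1-\alpha}dr.
\]
An atom $(z,\theta,r)$ represents a jump $r\theta$ of the noise at the point $z$. If $\varphi\in L^\alpha$ is $\R^N$-valued and vanishes for large $t$, then $\int\varphi\cdot dL$ is the limit in probability, as $\eps\to0$, of the sum of $r\,\theta\cdot\varphi(z)$ over the atoms with $r>\eps$. We have
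\begin{equation}\label{char}
E\,e^{i\int\varphi\cdot dL}=\exp\Big(-\int\Psi(\varphi(z))\,dz\Big),\qquad
\Psi(\xi)=c_\alpha\int_\Sp|\theta\cdot\xi|^\alpha\mu(d\theta).
\end{equation}

\begin{hypothesis}\label{nondeg}
The support of $\mu$ spans $\R^N$.
\end{hypothesis}

This is equivalent to $\Psi(\xi)\ge c|\xi|^\alpha$. We assume it from now on, and we fix a basis $\theta^1,\dots,\theta^N$ of $\R^N$ contained in the support of $\mu$.

For $t\le T$ we have $\int p(t,x)^\alpha dx\le Ct^{d(1-\alpha)/2}$. By \eqref{range},
\begin{equation}\label{scale}
\int_0^t\!\!\int_{\T^d}p(s,x)^\alpha\,dx\,ds\le Ct^{\alpha H}.
\end{equation}
Hence the $\R^N$-valued fields
\[
V^s(z)=\int_{\{t'>s\}}p(z-z')\,L(dz'),\qquad V=V^0,
\]
are well defined. They are continuous in probability, and we use progressively measurable versions.

The free evolution of $u_0$ can be absorbed in $b$ by a translation of the last variable. This preserves all our assumptions, so we take $u_0=0$. Extending $b$ by zero, we may also take $T$ to be an integer.

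\begin{definition}
A \emph{weak solution} of \eqref{SHE} consists of a filtered probability space, an $(\F_t)$-Poisson random measure $\cN$ as above, and a field $u=V+\psi$, where $\psi$ is continuous, adapted, and satisfies a.s.
\begin{equation}\label{mild}
\psi=G\big(b(\cdot,V+\psi)\big).
\end{equation}
It is \emph{strong} if $\psi=\Phi(V)$ for a causal Borel map $\Phi:L^0\to C(\overline D)$. \emph{Uniqueness in law} refers to the law of $u$ in $L^0$. \emph{Pathwise uniqueness} means that two weak solutions with the same noise coincide a.s.
\end{definition}

Assertion (iii) of Theorem \ref{main} refers to the deterministic equation \eqref{mild}, for a fixed realization of $V$.

Two observations will be used later. First, $\psi=G(b(\cdot,u))$ and $V=u-\psi$ are Borel functions of $u$, so the law of $u$ determines the law of $(V,\psi)$. Second, the law of $u$ is determined by its finite-dimensional distributions. Indeed, these give the joint moments of the variables $\int_Df(z,u(z))dz$ with $f$ bounded and continuous, and such variables generate the Borel $\sigma$-field of $L^0$.

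\begin{lemma}\label{lip}
Let $b$ be bounded, and Lipschitz in the last variable uniformly in $z$. For every $v\in L^0$ the equation $\psi=G(b(\cdot,v+\psi))$ has a unique solution $\Phi_b(v)$, and $\Phi_b$ is Borel and causal. If $N=1$ and $\tilde\psi=G(\tilde b(\cdot,v+\tilde\psi))$ for a bounded Borel $\tilde b\le b$, then $\tilde\psi\le\Phi_b(v)$. The same holds with both inequalities reversed.
\end{lemma}

\begin{proof}
The first part follows by Picard iteration. Let $K$ be the Lipschitz constant. The difference $w=\Phi_b(v)-\tilde\psi$ satisfies $w=G(hw+f)$ with $|h|\le K$ and $f\ge0$ bounded. Then $\tilde w=e^{Kt}w$ satisfies $\tilde w=G((h+K)\tilde w+e^{Kt}f)$. Iterating, we write $\tilde w$ as a series of non-negative terms.
\end{proof}

\section{Some estimates for the linear equation}

A \emph{box of size $\ell$} is a set $Q=[t,t+\ell^2)\times(x+[0,\ell)^d)$. We denote by $Q^+$ its translate by $\ell^2$ in time. The first lemma is all that is needed in case (B). It says that a force acting in $Q$ can be nearly cancelled by finitely many impulses in $Q^+$.

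\begin{lemma}\label{cancel}
Let $\beta\in(0,1)$. There are $c,C>0$ and an integer $J$ with the following property. For every box $Q\subset[0,T)\times\T^d$ of size $\ell\le1/2$ there are disjoint sets $E_1(Q),\dots,E_J(Q)\subset Q^+\times\Sp$, each of $dz\otimes\mu$-measure at least $c\ell^{d+2}$, such that, for any $(z_j,\theta_j)\in E_j(Q)$ and any $\R^N$-valued measure $\lambda$ on $Q$, one can find real numbers $c_j$ with
\begin{equation}\label{cancel1}
\sum_{j=1}^J|c_j|\le C|\lambda|,\qquad
\int_D|G(\lambda-\hat\lambda)|^\beta dz\le C|\lambda|^\beta\ell^{\,d+2-d\beta},
\end{equation}
where $\hat\lambda=\sum_jc_j\theta_j\delta_{z_j}$. The $c_j$ depend measurably on $\lambda$ and on the points $(z_j,\theta_j)$.
\end{lemma}

\begin{proof}
Fix an integer $q$ with $\beta(d+q)>d+2$. Let $\mathcal V$ be the space of $\R^N$-valued polynomials in $(t,x)$ of degree less than $q$, and let $J=\dim\mathcal V$. We lift $Q\cup Q^+$ to $\R^{1+d}$. Since $\mathcal V$ is invariant under translations and parabolic dilations, we may construct the sets $E_j$ for the unit box.

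Choose points in the interior of $Q^+$ at which scalar polynomials of degree less than $q$ can be uniquely interpolated. Pair each of them with each of $\theta^1,\dots,\theta^N$. For the resulting $J$ pairs $(z_j,\theta_j)$, the map $P\mapsto(\theta_j\cdot P(z_j))_j$ is an isomorphism from $\mathcal V$ onto $\R^J$. It remains so, with uniformly bounded inverse, when the pairs vary in small disjoint neighbourhoods $E_j$. These have positive measure. By duality there are unique $c_j$ such that $\lambda-\hat\lambda$ annihilates $\mathcal V$, and they satisfy the first bound in \eqref{cancel1}.

Return to size $\ell$, fix $z_Q\in Q$ and put $\rho=\|z-z_Q\|$. The integral of $|G(\lambda-\hat\lambda)|$ over $\{\rho\le4\ell\}$ is at most $C\ell^2|\lambda|$. By H\"older's inequality,
\[
\int_{\{\rho\le4\ell\}}|G(\lambda-\hat\lambda)|^\beta dz\le C\ell^{(d+2)(1-\beta)}(\ell^2|\lambda|)^\beta=C|\lambda|^\beta\ell^{\,d+2-d\beta}.
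\]
If $\rho>4\ell$, subtract from $p(z-\cdot)$ its Taylor polynomial of degree $q-1$ at $z_Q$. By \eqref{kernel}, $|G(\lambda-\hat\lambda)(z)|\le C|\lambda|\ell^q\rho^{-d-q}$. By the choice of $q$, integrating the $\beta$-th power over $\{\rho>4\ell\}$ gives the same bound.
\end{proof}

The rest of this section serves case (A). We first show that a solution of the backward heat equation is controlled by its values at the atoms of a Poisson process.

\begin{lemma}\label{observe}
Let $1<\alpha<2$, $c_1>0$ and $B=(0,1)\times(-1,1)^d$. Let $\cP$ be a Poisson process on $B\times\Sp\times(0,\infty)$ with intensity $c_1t\,dz\,\mu(d\theta)\,r^{-1-\alpha}dr$. There is a positive random variable $W$ with $EW<\infty$ such that, a.s.,
\begin{equation}\label{obs}
|\varphi(0)|^2+|D_x\varphi(0)|^2\le W^2\sum_{(z,\theta,r)\in\cP}r^2\,(\theta\cdot\varphi(z))^2
\end{equation}
for all $\varphi\in C^\infty(\overline B;\R^N)$ with $(\partial_t+\Delta)\varphi=0$.
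\end{lemma}

\begin{proof}
Choose neighbourhoods $S_l$ of $\theta^l$ in $\Sp$ and $c_0>0$ such that
\begin{equation}\label{caps}
\max_{l\le N}|\theta_l\cdot y|\ge2c_0|y|\qquad\text{for all }y\in\R^N,\ \theta_1\in S_1,\dots,\theta_N\in S_N.
\end{equation}
Put $k=d+5$. For $j\ge0$ consider the boxes $R\subset\overline B$ of the standard grid of size $2^{-j}$. Let $r(R,l)$ be the largest $r$ among the points of $\cP$ with $(z,\theta)\in R\times S_l$, and set
\[
Y=\inf_{j,R,l}\,2^{jk}\,r(R,l).
\]
We have $\int_Rt\,dz\ge c2^{-j(d+4)}$ and $k\alpha\ge d+5$. Thus, for $0<y\le1$,
\[
P(Y<y)\le C\sum_{j\ge0}2^{j(d+2)}\exp(-c\,2^jy^{-\alpha})\le C\exp(-c\,y^{-\alpha}).
\]
In particular $E[1/Y]<\infty$. We prove \eqref{obs} with $W=C/Y$.

Let $\zeta(z)=\min(\sqrt{1-t},\,1-|x|_\infty)$, and let $A$ be the maximum of $\zeta^k|\varphi|$ on $\overline B$. We may assume $A>0$. Let $z_*$ be a maximum point and put $h=\zeta(z_*)>0$. Consider the cylinders
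\[
K_\eta=[t_*,t_*+\eta^2h^2]\times\{|x-x_*|_\infty\le\eta h\}.
\]
On $K_{1/2}\subset\overline B$ we have $\zeta\ge h/2$, and hence $|\varphi|\le2^k|\varphi(z_*)|$. The interior estimates for the backward heat equation give $h|D_x\varphi|+h^2|\partial_t\varphi|\le C|\varphi(z_*)|$ on $K_{1/4}$. So there is $\eta\in(0,1/4]$, independent of $\varphi$, such that
\[
|\varphi-\varphi(z_*)|\le c_0|\varphi(z_*)|\quad\text{on }K_\eta.
\]
The cylinder $K_\eta$ contains a grid box of size $2^{-j}\ge\eta h/4$. For each $l$ this box carries a point of $\cP$ with $\theta\in S_l$ and $r\ge cYh^k$. By \eqref{caps}, one of these $N$ points satisfies
\[
r\,|\theta\cdot\varphi(z)|\ge cYh^k\,c_0|\varphi(z_*)|=c\,c_0YA.
\]
Finally, $\zeta\ge1/2$ on $[0,1/4]\times\{|x|_\infty\le1/2\}$, so the interior estimates also give $|\varphi(0)|+|D_x\varphi(0)|\le CA$.
\end{proof}

We now fix the setting of the main estimate. Let $m\ge1$ and $n\ge0$. Let $z_1,\dots,z_{m+n}$ be distinct points of $D$ with
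\[
t_{m+1}>t_{m+2}>\dots>t_{m+n}.
\]
The first $m$ points are arbitrary. Each of the others carries an index $l_i\in\{1,\dots,N\}$, and we call $(z_i,l_i)$ a \emph{node}. For $i>m$ put
\[
\rho_i=1\wedge\min_{j<i}\|z_i-z_j\|,\qquad
\nabla_i=\sum_{j<i}p(z_j-z_i)\,\frac{\partial}{\partial y_j^{l_i}}.
\]
Thus $\nabla_i$ is a directional derivative on $(\R^N)^{m+n}$. It describes the response of the values at the points $z_j$ to a unit impulse at $z_i$. Let $\gamma_n^s$ be the law of $(V^s(z_j))_{j\le m+n}$, and define the distribution
\[
\Gamma_n^s=(-1)^n\,\nabla_{m+1}\cdots\nabla_{m+n}\,\gamma_n^s.
\]

\begin{theorem}\label{deriv}
Let $\alpha>1$, $n\ge1$ and $0\le s\le t_{m+n}$. Then $\Gamma_n^s$ is a finite signed measure, and
\begin{equation}\label{deriv1}
|\Gamma_n^s|\le C^n\prod_{i=m+1}^{m+n}\rho_i^{-(d+2)/\alpha},
\end{equation}
where $C$ depends only on $d,N,\alpha,\mu$.
\end{theorem}

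\begin{proof}
\emph{Step 1: dividing the noise among the nodes.} For $i>m$ let $h_i=\rho_i/4$ and
\[
B_i=(t_i,t_i+h_i^2)\times\{|x-x_i|_\infty<h_i\},\qquad
\chi_i(z)=\frac{t-t_i}{2h_i^2}\,1_{B_i}(z).
\]
We claim that $\sum_i\chi_i\le1$. Fix $z$. If $z\in B_i\cap B_j$ and $j<i$, then
\[
4h_i\le\|z_i-z_j\|<h_i+h_j,
\]
so $h_j>3h_i$. If $i_0$ is the largest index with $z\in B_{i_0}$, then $t-t_j\le t-t_{i_0}\le h_{i_0}^2$ for $m<j\le i_0$. Hence $\sum_i\chi_i(z)\le\frac12\sum_{k\ge0}9^{-k}<1$.

For $\xi\in(\R^N)^{m+n}$ put $\varphi_\xi(z)=\sum_j\xi_j\,p(z_j-z)$. By \eqref{char}, the Fourier transform of $\gamma_n^s$ is $\exp(-\int_{\{t>s\}}\Psi(\varphi_\xi)dz)$. All the $B_i$ lie in $\{t>s\}$. Therefore
\begin{equation}\label{factor}
\gamma_n^s=\pi_0*\pi_{m+1}*\dots*\pi_{m+n},
\end{equation}
where $\pi_i$ is the stable law with Fourier transform $\exp(-\int\chi_i\Psi(\varphi_\xi)dz)$, and $\chi_0=1_{\{t>s\}}-\sum_{i>m}\chi_i$.

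\smallskip\noindent\emph{Step 2: one derivative for each factor.} Fix $i>m$. On $\overline B_i$ the terms of $\varphi_\xi$ with $j\ge i$ vanish, and the singularities of the other terms are at distance at least $4h_i$ from $z_i$. So $\varphi_\xi$ is smooth on $\overline B_i$ and solves the backward heat equation there.

Let $\cP_i$ be a Poisson process with intensity $c\,\chi_i(z)dz\,\mu(d\theta)\,r^{-1-\alpha}dr$. The quadratic form
\[
q_i(\xi)=\sum_{(z,\theta,r)\in\cP_i}r^2(\theta\cdot\varphi_\xi(z))^2
\]
is a.s.\ finite, because $\alpha<2$. The integral $\int_0^\infty(1-e^{-r^2y^2/2})r^{-1-\alpha}dr$ is a constant multiple of $|y|^\alpha$. Hence, for a suitable $c=c(\alpha)$, the Fourier transform of $\pi_i$ equals $Ee^{-q_i(\xi)/2}$. This is the usual representation of $\pi_i$ as a mixture of centred Gaussian laws, here with covariance forms $q_i$.

Let $v_i$ be the direction of $\nabla_i$. Then $v_i\cdot\xi$ is the $l_i$-th component of $\varphi_\xi(z_i)$. Rescale $B_i$ to $B$ and divide $r$ by $h_i^{(d+2)/\alpha}$. This turns $\cP_i$ into the process of Lemma \ref{observe}, with $c_1=c/2$. Thus
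\[
(v_i\cdot\xi)^2\le w_i^2\,q_i(\xi)\quad\text{for all }\xi,\qquad w_i=W_i\,h_i^{-(d+2)/\alpha},
\]
where $W_i$ has the law of $W$. Given $\cP_i$, a Gaussian vector with covariance form $q_i$ can therefore be written as $X+\mathbf g\,v_i/w_i$, with $\mathbf g$ standard normal and independent of $X$. For a test function $f$, integration by parts in $\mathbf g$ gives
\[
\big|E[\nabla_if(X+\mathbf g\,v_i/w_i)\mid\cP_i]\big|
=w_i\big|E[\mathbf g\,f(X+\mathbf g\,v_i/w_i)\mid\cP_i]\big|\le w_i\|f\|_\infty.
\]
So $\nabla_i\pi_i$ is a measure of norm at most $Ew_i\le C\rho_i^{-(d+2)/\alpha}$. Letting each $\nabla_i$ act on the factor $\pi_i$ in \eqref{factor}, we obtain \eqref{deriv1}.
\end{proof}

It remains to integrate \eqref{deriv1} over the nodes. Let
\[
\Delta_n=\{(z_{m+1},\dots,z_{m+n})\in D^n:\ t_{m+1}>\dots>t_{m+n}\}.
\]

\begin{lemma}\label{forest}
If $0<a<d+2$, there is $C=C(a,d,m,T)$ such that, for all $n\ge1$,
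\[
\int_{\Delta_n}\prod_{i=m+1}^{m+n}\rho_i^{-a}\,dz_{m+1}\cdots dz_{m+n}\le\frac{(Cn^{a/(d+2)})^n}{n!}.
\]
\end{lemma}

\begin{proof}
For an unordered configuration in $D^n$, define $\rho_i$ using the indices $j$ such that $j\le m$ or $t_j>t_i$. The product is then symmetric, and the required integral is $1/n!$ times the integral over $D^n$. Put $\eps=n^{-1/(d+2)}$ and $k(z)=\|z\|^{-a}1_{\{\|z\|<\eps\}}$. Then $\int k\,dz\le C\eps^{-a}/n$, and
\[
\rho_i^{-a}\le\eps^{-a}+\sum_{j\ne i}k(z_i-z_j)\,1_{\{j\le m\ \text{or}\ t_j>t_i\}}.
\]
Expand the product. In each term, every $i>m$ either has one parent $j$ or has none. A term containing a cycle vanishes, because of the indicators. The other terms are indexed by forests. In these we drop the indicators and integrate one leaf at a time. A vertex without parent contributes $T\eps^{-a}$, and any other vertex contributes at most $\int k\,dz$. The sum of all terms is at most
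\[
\Big(T\eps^{-a}+(m+n)\int k\,dz\Big)^n\le(C\eps^{-a})^n.\qedhere
\]
\end{proof}

\section{The main result}

We begin with uniqueness in law in case (A).

\begin{theorem}\label{borel}
If $\alpha>1$ and $b$ is bounded and Borel, then uniqueness in law holds for \eqref{SHE}.
\end{theorem}

\begin{proof}
Let $u$ be a weak solution. For $s\in[0,T]$ we switch off the drift at time $s$:
\[
u^s=V+G\big(1_{\{t<s\}}\,b(\cdot,u)\big).
\]
Then $u^0=V$, and $u^s(z)=u(z)$ if $t\le s$. Moreover $u^s=Y^s+V^s$, where $Y^s$ is $\F_s$-measurable, $Y^0=0$, and $V^s$ is independent of $\F_s$.

For a finite family $Z=(z_j)$ write $u^s(Z)=(u^s(z_j))_j$. This vector is absolutely continuous in $s$. For $f\in C_c^\infty$ the ordinary chain rule gives
\begin{multline}\label{chain}
Ef(u^s(Z))=Ef(V(Z))\\
+\sum_{l=1}^N\int_{\{0<t'<s\}}E\Big[b^l(z',u(z'))\sum_jp(z_j-z')\frac{\partial f}{\partial y_j^l}(u^{t'}(Z))\Big]dz'.
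\end{multline}

Fix distinct points $z_1,\dots,z_m\in D$. Given $n$ nodes, let $Z_n=(z_j)_{j\le m+n}$. Put $s_n=t_{m+n}$ if $n\ge1$, and $s_0=T$. For $s\le s_n$ and a bounded Borel function $f$ on $(\R^N)^{m+n}$, define
\[
R_n^s(f)=E\int f(Y^s(Z_n)+y)\,\Gamma_n^s(dy).
\]
We claim that
\begin{equation}\label{step}
R_n^{s_n}(f)=\int f\,d\Gamma_n^0+\sum_{l=1}^N\int_{\{0<t'<s_n\}}R_{n+1}^{t'}\big(f\otimes b^l(z',\cdot)\big)\,dz',
\end{equation}
where the additional node in $R_{n+1}$ is $(z',l)$.

First let $f\in C_c^\infty$, and put $\tilde f=\nabla_{m+1}\cdots\nabla_{m+n}f$. By independence, $R_n^s(f)=E\tilde f(u^s(Z_n))$. We have $V^{t'}(z')=0$ and $Y^{t'}(z')=u(z')$, and none of the derivatives acts on the last variable. Hence $\Gamma_{n+1}^{t'}=(-\nabla_{m+n+1}\Gamma_n^{t'})\otimes\delta_0$. Since $u(z')$ is $\F_{t'}$-measurable,
\[
R_{n+1}^{t'}\big(f\otimes b^l(z',\cdot)\big)=E\big[b^l(z',u(z'))\,\nabla_{m+n+1}\tilde f(u^{t'}(Z_n))\big].
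\]
So \eqref{step} is \eqref{chain} applied to $\tilde f$. By Theorem \ref{deriv}, the norm $|\Gamma_{n+1}^{t'}|$ is integrable in $z'$, because $(d+2)/\alpha<d+2$. Thus both sides of \eqref{step} are integrals of $f$ against finite signed measures. The identity therefore extends to all bounded Borel $f$. Measurability in the nodes follows by a monotone class argument.

Now let $f_0$ be bounded and Borel on $(\R^N)^m$, and put
\[
f_n(y)=f_0(y_1,\dots,y_m)\prod_{i=m+1}^{m+n}b^{l_i}(z_i,y_i).
\]
We have $R_0^T(f_0)=Ef_0(u(Z_0))$. After $n$ iterations of \eqref{step}, the remainder is $\sum_{(l_i)}\int_{\Delta_n}R_n^{s_n}(f_n)$. By Theorem \ref{deriv} and Lemma \ref{forest}, its modulus is at most
\[
\|f_0\|_\infty\,\frac{(C\|b\|_\infty n^{1/\alpha})^n}{n!},
\]
which tends to $0$ because $\alpha>1$. We conclude that
\begin{equation}\label{series}
Ef_0(u(z_1),\dots,u(z_m))=\sum_{n\ge0}\sum_{(l_i)}\int_{\Delta_n}\Big(\int f_n\,d\Gamma_n^0\Big)dz_{m+1}\cdots dz_{m+n}.
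\end{equation}
The right-hand side does not depend on the solution.
\end{proof}

The first step of the expansion also allows us to pass to the limit in a measurable drift.

\begin{lemma}\label{limit}
Let $\alpha>1$. Let $b_n,b$ be Borel and uniformly bounded, and suppose that $b_n(z,\cdot)\to b(z,\cdot)$ a.e.\ in $\R^N$ for every $z$. Let $u_n$ be weak solutions with drifts $b_n$, defined on one probability space, possibly with different noises. If $u_n\to u$ in measure on $\Omega\times D$, then $b_n(\cdot,u_n)\to b(\cdot,u)$ in measure on $\Omega\times D$.
\end{lemma}

\begin{proof}
Arguing along subsequences, we may assume that $u_n(z)\to u(z)$ a.s.\ for almost every $z$. Fix such a $z$. For $s<t$ the variable $V^s(z)$ has a smooth density $k_s$, by Hypothesis \ref{nondeg}. Apply \eqref{step} to the solution $u_n$, with the single point $z$ and no nodes. For a Borel set $A$ of Lebesgue measure $|A|\le\eta$, we get $P(u_n(z)\in A)\le\omega(\eta)$, where
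\[
\omega(\eta)=\sup_{|A'|\le\eta}\int_{A'}k_0+C\int_{\{0<t'<t\}}p(z-z')\sup_{|A'|\le\eta}\Big(\int_{A'}|Dk_{t'}|\Big)dz'.
\]
By Theorem \ref{deriv} the integrand is at most $C(1\wedge\|z-z'\|)^{-(d+2)/\alpha}$. So $\omega(\eta)\to0$ as $\eta\to0$, by dominated convergence. For open $A$ the same bound holds for $u(z)$.

Given $R$ and $\eta$, the theorems of Egorov and Lusin provide an open set $A$ with $|A|\le\eta$ such that, on $\{|y|\le R\}\setminus A$, the function $b(z,\cdot)$ is continuous and $b_n(z,\cdot)\to b(z,\cdot)$ uniformly. It follows that $b_n(z,u_n(z))\to b(z,u(z))$ in probability.
\end{proof}

We turn to uniqueness in law in case (B).

\begin{theorem}\label{holder}
If $b$ is bounded and $\beta$-H\"older with $\max(\beta_*,0)<\beta<1$, then uniqueness in law holds for \eqref{SHE}.
\end{theorem}

\begin{proof}
The inequality $\beta>\beta_*$ is equivalent to $d+2-d\beta>(1-\beta)(d+2)/\alpha$. So we can fix a number $a>(d+2)/\alpha$ and integers $1\le k_0<k_1$ such that
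\begin{equation}\label{param}
\kappa:=d+2-d\beta-a(1-\beta)>0,\qquad k_0\kappa\ge a+1,\qquad 2\beta k_1>ak_0.
\end{equation}
Let $M$ be a large integer. All constants below are independent of $M$. For $k_0\le k\le k_1$ put
\[
\ell_k=M^{-k},\qquad\eps_k=\ell_k^{\,a},
\]
and let $\cQ_k$ be the partition of $[0,T)\times\T^d$ into grid boxes of size $\ell_k$. By mollification in the last variable, choose a drift $b_M$ as in Lemma \ref{lip} with $\|b-b_M\|_\infty\le\ell_{k_1}^{2\beta}$.

Let $u$ be a weak solution. We shall construct a copy $V'$ of $V$ such that $u'=V'+\Phi_{b_M}(V')$ satisfies
\begin{equation}\label{goal}
E\int_D1\wedge|u-u'|\,dz\longrightarrow0\qquad\text{as }M\to\infty.
\end{equation}
The law of $u'$ does not depend on the solution $u$, so this proves the theorem.

\smallskip\noindent\emph{Step 1: the jumps to be modified.} Enlarge the probability space by attaching independent marks, uniform on $[0,1]$, to the atoms of $\cN$ with $r\ge\eps_{k_1}$. Each mark is added to the filtration at the time of its atom. The intervals $[\eps_k,2\eps_k)$ are disjoint for large $M$. Call an atom \emph{free of level $k$} if $r\in[\eps_k,2\eps_k)$ and its mark is less than $(r/2\eps_k)^{1+\alpha}$. These atoms have intensity $(2\eps_k)^{-1-\alpha}dz\,\mu(d\theta)\,dr$. Their sizes can thus be written as $r=\eps_k(1+U)$, with $U$ uniform on $[0,1)$.

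Let $\cS$ be the $\sigma$-field generated by the atoms that are not free, together with the positions, directions and levels of the free atoms. The marked process after time $s$ is independent of $\F_s$. Hence, for every $s$,
\begin{equation}\label{unif}
\text{given $\cS\vee\F_s$, the variables $U$ of the free atoms after time $s$ are i.i.d.\ uniform.}
\end{equation}

Let $\Omega_M\in\cS$ be the event that, for all $k$, all $Q\in\cQ_k$ and all $j\le J$, the set $E_j(Q)$ of Lemma \ref{cancel} carries a free atom of level $k$. The number of such atoms in one set is Poisson with mean at least $cM^{k(a\alpha-d-2)}$, and the number of sets is polynomial in $M$. Hence $P(\Omega_M)\to1$.

On $\Omega_M$ we \emph{select} the earliest such atom in each $E_j(Q)$. We label the selected atoms by $i$. Each has a position $z_i$, a direction $\theta_i$, a variable $U_i$, a level $k(i)$, and a box $Q(i)$ with $z_i\in Q(i)^+$.

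\smallskip\noindent\emph{Step 2: the coupling.} Outside $\Omega_M$ put $V'=V$ and $\tau=0$, and let all the forces below be zero. On $\Omega_M$ we replace each $U_i$ by a variable $U_i'\in[0,1)$, so that
\[
V'=V+\sum_i\eps_{k(i)}(U_i'-U_i)\,\theta_i\,p(\cdot-z_i).
\]
The $U_i'$, together with real numbers $c_i,e_i$, measures $\lambda_Q$ and a time $\tau$, are defined by the following rules.
\begin{itemize}
\item[(a)] For $Q\in\cQ_{k_1}$, let $\lambda_Q=1_Qf\,dz$, where
\[
f(z)=1_{\{t<\tau\}}\big(b(z,u(z))-b_M(z,u'(z))\big).
\]
\item[(b)] For $Q\in\cQ_k$ with $k<k_1$, let $\lambda_Q$ be the sum of $e_i\theta_i\delta_{z_i}$ over the selected atoms of level $k+1$ with $z_i\in Q$.
\item[(c)] For $Q\in\cQ_k$, apply Lemma \ref{cancel} to $\lambda_Q$ and to the atoms with $Q(i)=Q$. This gives $\hat\lambda_Q=\sum c_i\theta_i\delta_{z_i}$. For these atoms put
\begin{equation}\label{round}
e_i=\eps_k\big\lfloor U_i+c_i/\eps_k\big\rfloor,\qquad U_i'=U_i+(c_i-e_i)/\eps_k.
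\end{equation}
\item[(d)] Let $\tau$ be the minimum of $T$ and of the times $t_i$ with $k(i)=k_0$ and $e_i\ne0$.
\end{itemize}
These rules define a finite recursion over the selected atoms, in chronological order. Indeed, when atom $i$ is reached, $V'$ is known before time $t_i$. By causality so are $u'$ and $f$. The box $Q(i)$ lies before time $t_i$, so $\lambda_{Q(i)}$ is known as well.

We check that $V'$ has the law of $V$. List all the free atoms chronologically, and put $c_i=0$, $U_i'=U_i$ for those not selected. For each of them choose an $\cS$-measurable rational time $s_i<t_i$, later than the preceding free atom and, if the atom is selected, later than the box $Q(i)$. On the event $\{s_i=s\}$, the number $c_i$ and the earlier variables $U_j'$ are $\cS\vee\F_s$-measurable, while $U_i$ is conditionally uniform by \eqref{unif}. By \eqref{round}, $U_i'$ equals $U_i+c_i/\eps_{k(i)}$ modulo $1$, so it is conditionally uniform too. Thus, given $\cS$, the $U_i'$ are i.i.d.\ uniform. The modified point process therefore has the law of $\cN$, and $V'$ is its stochastic convolution.

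If $U$ is uniform on $[0,1)$ and $y\in\R$, then $\lfloor U+y\rfloor$ has mean $y$ and does not change sign. So the same conditioning gives
\begin{equation}\label{mean}
E\big[\,|e_i|\mid\cS\,\big]=E\big[\,|c_i|\mid\cS\,\big].
\end{equation}

\smallskip\noindent\emph{Step 3: the estimate.} Put
\[
F=E\int_D|f|\,dz<\infty,\qquad I=E\int_{D\cap\{t<\tau\}}|u-u'|^\beta dz.
\]
Since $b$ is $\beta$-H\"older,
\begin{equation}\label{FI}
F\le CI+C\ell_{k_1}^{2\beta}.
\end{equation}
By \eqref{mean} and the first bound in \eqref{cancel1},
\[
E\sum_{k(i)=k}|e_i|\le C\,E\sum_{Q\in\cQ_k}|\lambda_Q|.
\]
The number of levels is fixed. Using (a), (b) and downward induction on $k$, we get
\begin{equation}\label{mass}
E\sum_{Q\in\cQ_k}|\lambda_Q|+E\sum_{k(i)=k}|e_i|\le CF,\qquad k_0\le k\le k_1.
\end{equation}

By \eqref{round}, for $t<\tau$ we have
\[
u-u'=G\Big(f\,dz+\sum_i(e_i-c_i)\theta_i\delta_{z_i}\Big).
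\]
Before time $\tau$, each non-zero term $e_i\theta_i\delta_{z_i}$ has level greater than $k_0$, and so belongs to exactly one measure $\lambda_Q$. By causality,
\[
u-u'=\sum_{k=k_0}^{k_1}\sum_{Q\in\cQ_k}G(\lambda_Q-\hat\lambda_Q)\qquad\text{for }t<\tau.
\]
The function $y\mapsto y^\beta$ is subadditive, so the second bound in \eqref{cancel1} yields
\begin{equation}\label{Isum}
I\le C\sum_{k=k_0}^{k_1}E\sum_{Q\in\cQ_k}|\lambda_Q|^\beta\,\ell_k^{\,d+2-d\beta}.
\end{equation}
For $k=k_1$ we have $|\lambda_Q|\le C\ell_{k_1}^{d+2}$, because $f$ is bounded. This level contributes at most $C\ell_{k_1}^{2\beta}$ to \eqref{Isum}. For $k<k_1$, the norm $|\lambda_Q|$ is an integer multiple of $\eps_{k+1}$, by (b) and \eqref{round}. Hence, by \eqref{param},
\[
|\lambda_Q|^\beta\ell_k^{\,d+2-d\beta}\le|\lambda_Q|\,\eps_{k+1}^{\beta-1}\,\ell_k^{\,d+2-d\beta}
=|\lambda_Q|\,M^{a(1-\beta)-k\kappa}\le M^{-1}|\lambda_Q|.
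\]
From \eqref{mass} and \eqref{Isum} we obtain $I\le CM^{-1}F+C\ell_{k_1}^{2\beta}$. Together with \eqref{FI} this gives, for large $M$,
\[
I+F\le CM^{-2\beta k_1}.
\]
Finally, a non-zero $e_i$ of level $k_0$ has modulus at least $\eps_{k_0}$. By \eqref{mass} and \eqref{param},
\[
P(\tau<T)\le P(\Omega_M^c)+CF/\eps_{k_0}\le P(\Omega_M^c)+CM^{ak_0-2\beta k_1}\longrightarrow0.
\]
The left-hand side of \eqref{goal} is at most $I+T\,P(\tau<T)$, and \eqref{goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $b_n$ be standard mollifications of $b$ in the last variable. They are uniformly bounded, and each is Lipschitz in that variable. For every $z$ they converge to $b(z,\cdot)$ a.e. In case (B) the convergence is uniform.

\smallskip\noindent(i) Uniqueness is given by Theorems \ref{borel} and \ref{holder}. For existence, let $\psi_n=\Phi_{b_n}(V)$. These fields take values in a fixed compact subset of $C(\overline D)$, so the laws of $(\cN,V,\psi_n)$ are tight. By Skorokhod's theorem there are, along a subsequence, copies $(\cN_n,V_n,\tilde\psi_n)$ converging a.s.\ to some $(\tilde\cN,\tilde V,\tilde\psi)$.

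The pair $(\tilde\cN,\tilde V)$ has the law of $(\cN,V)$. For each $t$, the independence between the point process after time $t$ and the triple up to time $t$ passes to the limit. So $\tilde\cN$ is a Poisson random measure for the filtration generated by $\tilde\cN$ and $\tilde\psi$. Moreover, $b_n(\cdot,V_n+\tilde\psi_n)\to b(\cdot,\tilde V+\tilde\psi)$ in measure. This is clear in case (B), and follows from Lemma \ref{limit} in case (A). Hence the limit satisfies \eqref{mild}.

\smallskip\noindent(ii) and (iii). Let $N=1$. Suppose that there is a strong solution $V+\Phi(V)$, and let $V+\psi$ be any weak solution. By (i), the pair $(V,\psi)$ has the law of $(V,\Phi(V))$, so $\psi=\Phi(V)$ a.s. Thus strong existence implies pathwise uniqueness.

Assume first that $b$ is continuous in the last variable; this includes case (B). The Lipschitz drifts
\[
b_n^+(z,y)=\sup_{y'}\big(b(z,y')-n|y-y'|\big),\qquad b_n^-(z,y)=\inf_{y'}\big(b(z,y')+n|y-y'|\big)
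\]
converge monotonically to $b$, locally uniformly in $y$. By Lemma \ref{lip}, for every $v\in L^0$ the functions $\Phi_{b_n^\pm}(v)$ converge monotonically to limits $\Phi^\pm(v)$. By compactness the convergence is uniform. The limits solve $\psi=G(b(\cdot,v+\psi))$, and every solution of this equation lies between them. Both $\Phi^+$ and $\Phi^-$ define strong solutions, so $\Phi^+(V)=\Phi^-(V)$ a.s. This proves (ii) and (iii) for such drifts.

It remains to construct a strong solution in case (A). Following \cite{GP}, put $b_{n,k}=\min_{n\le j\le k}b_j$. By Lemma \ref{lip}, $\Phi_{b_{n,k}}$ decreases to a map $\Phi_n$ as $k\to\infty$, and $\Phi_n$ increases to a map $\Phi$ as $n\to\infty$. All these maps are Borel and causal. By Lemma \ref{limit}, $V+\Phi_n(V)$ solves the equation with drift $\inf_{j\ge n}b_j$. For every $z$ these drifts converge a.e.\ to $b(z,\cdot)$. A second application of Lemma \ref{limit} shows that $V+\Phi(V)$ solves \eqref{SHE}.
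\end{proof}

\begin{remark}
The proof of Theorem \ref{holder} does not use the symmetry of $\mu$. It changes finitely many jumps and leaves any deterministic compensator untouched. It therefore applies also to the one-sided stable noises of \cite{Mu,My}.
\end{remark}

\section{Sharpness and drifts in divergence form}

As in \cite{TTW}, the counterexample has two solutions that leave zero faster than the noise does. Here the noise has singularities in every space-time region, so we estimate the solutions in mean.

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\sigma=1/(1-\beta)$, so that $1<\sigma<H$. Put $\chi(y)=\max(-1,\min(1,y))$ and
\[
b(t,y)=\sigma t^{\sigma-1}\chi(y/t^\sigma).
\]
This drift is bounded. It is $\beta$-H\"older, because $|\chi(y)-\chi(y')|\le2|y-y'|^\beta$ and $\sigma-1=\sigma\beta$.

Let $b_\eps=\sigma t^{\sigma-1}$ for $t<\eps$, and $b_\eps=b$ for $t\ge\eps$. These drifts are Lipschitz in $y$ and decrease as $\eps\downarrow0$. By Lemma \ref{lip}, $\Phi_{b_\eps}$ decreases to a map $\Phi$. By dominated convergence, $V+\Phi(V)$ is a strong solution.

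Put $w=t^\sigma-\Phi_{b_\eps}(V)$. Then $w=Gf$, where $f=0$ for $t<\eps$ and, for $t\ge\eps$,
\[
0\le f=\sigma t^{\sigma-1}\Big(1-\chi\Big(1-\frac{w-V}{t^\sigma}\Big)\Big)\le\frac\sigma t\big(w+|V|\wedge2t^\sigma\big).
\]
By \eqref{char} and \eqref{scale}, $P(|V(z)|>y)\le Ct^{\alpha H}y^{-\alpha}$. Since $\alpha<1$, it follows that
\[
E\big[|V(z)|\wedge2t^\sigma\big]\le Ct^{\sigma+\eta},\qquad\eta=\alpha(H-\sigma)>0.
\]
The function $m(t)=E\int w(t,x)dx$ vanishes at $t=\eps$ and satisfies $m'\le(\sigma/t)(m+Ct^{\sigma+\eta})$ for a.e.\ $t>\eps$. Hence $m(t)\le Ct^{\sigma+\eta}$, uniformly in $\eps$. Letting $\eps\to0$, we find
\[
E\int_{\T^d}\Phi(V)(t,x)\,dx\ge t^\sigma-Ct^{\sigma+\eta}>0\qquad\text{for small }t>0.
\]
Since $b$ is odd in $y$, the field $V-\Phi(-V)$ is also a strong solution. Since $V$ is symmetric, the corresponding mean is negative for small $t$. The law of $u$ determines that of $\psi$, so the two solutions have different laws.
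\end{proof}

\begin{proof}[Proof of Theorem \ref{flux}]
Write $g_0=b$, $p_0=p$, and $p_k=\partial_{x_k}p$ for $1\le k\le d$, with $p_k=0$ for $t\le0$. Solutions of \eqref{burgers} are defined as before, with \eqref{mild} replaced by
\[
\psi(z)=\sum_{k=0}^d\int_Dp_k(z-z')\,g_k(z',u(z'))\,dz'.
\]
We have $\int|p_k(t,x)|dx\le Ct^{-1/2}$. So the new integral operators are again causal and compact from $L^\infty(D)$ to $C(\overline D)$, and Picard iteration applies to Lipschitz coefficients. The map $s\mapsto u^s(z)$ is still absolutely continuous.

In the expansion, each node now also carries an index $k_i\in\{0,\dots,d\}$, and $p$ is replaced by $p_{k_i}$ in $\nabla_i$. If $k_i\ge1$, then $v_i\cdot\xi$ is a component of $-\partial_{x_{k_i}}\varphi_\xi(z_i)$. We use the gradient term in \eqref{obs}, which after rescaling costs one more factor $h_i^{-1}$. Thus Theorem \ref{deriv} holds with $(d+2)/\alpha$ replaced by
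\[
a=\frac{d+2}\alpha+1.
\]

In the Gaussian case, \eqref{char} holds with $\Psi(\xi)=|\xi|^2/2$, and $\pi_i$ is itself Gaussian with covariance form $\int\chi_i|\varphi_\xi|^2dz$. In the notation of the proof of Lemma \ref{observe}, with $c_0=1/2$, we have $|\varphi|\ge|\varphi(z_*)|/2$ on $K_\eta$.This gives
\[
\int_Bt\,|\varphi|^2dz\ge c\,h^{d+4}|\varphi(z_*)|^2\ge cA^2\ge c\big(|\varphi(0)|^2+|D_x\varphi(0)|^2\big),
\]
which replaces \eqref{obs}. By scaling we obtain the same bound on $\Gamma_n^s$, with $\alpha=2$.

In both cases our assumptions say that $a<d+2$; in the Gaussian case $a=5/2<3$. By Lemma \ref{forest}, the remainder of order $n$ is at most $(Cn^{a/(d+2)})^n/n!$, which tends to $0$. The proofs of Theorem \ref{borel}, Lemma \ref{limit} and Theorem \ref{main}(i) now apply without further change, with a Brownian sheet in place of $\cN$ in the Gaussian case.
\end{proof}

\end{document}
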